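\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\Cx{\mathbb{C}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\one{\mathbf{1}}
\newcommand\cG{\mathcal{G}}
\newcommand\cN{\mathcal{N}}
\newcommand\cU{\mathcal{U}}
\newcommand\im{\operatorname{Im}}
\newcommand\loc{\mathrm{loc}}
\newcommand\jz{\langle z\rangle}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title[Global estimates for non-elliptic Schr\"odinger equations]
{Global estimates for non-elliptic Schr\"odinger equations with large
potentials and large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

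\begin{abstract}
We prove global Strichartz estimates and asymptotic completeness for
non-elliptic Schr\"odinger equations on $\RR^n$, $n\geq 3$, with any real
time-dependent potential dominated by an $L^{n/2}$ function, without smallness
or spectral assumptions. We also show that every $L^2$ solution of the
non-elliptic Hartree equation scatters, for any real interaction in $L^{n/2}$.
\end{abstract}

\maketitle

\section{Introduction and results}

This paper concerns the long time behavior of Schr\"odinger equations whose
dispersion relation is an {\em indefinite} quadratic form. These equations
describe wave packets near a frequency at which the Hessian of the dispersion
relation has eigenvalues of both signs, as happens for gravity water waves and in
optics; see Ghidaglia and Saut \cite{GS:Nonelliptic} and the survey of Saut and
Wang \cite{SW}. Their energy is not coercive, and the two basic non-perturbative
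questions are whether waves still disperse in a {\em large} potential, and what
happens to {\em large} solutions of the nonlinear equations. We answer the first
for short range potentials with arbitrary time dependence, and the second for
short range Hartree interactions of arbitrary sign.

For comparison, we first describe the elliptic theory, that is, the theory of
$$
(i\pa_t+\Delta-V(t,z))u=0,\qquad z\in\RR^n,\ n\geq3.
$$
Let $2^*=\frac{2n}{n-2}$ and $2_*=\frac{2n}{n+2}$, and for an interval $I$ let
$$
S(I)=C_b(I;L^2)\cap L^2(I;L^{2^*}),\qquad N(I)=L^1(I;L^2)+L^2(I;L^{2_*}).
$$
For $V=0$, Keel and Tao \cite{KT} proved that
$\|u\|_{S(\RR)}\leq C\|u(0)\|_2$, and this persists if $V$ is small in
$L^\infty_tL^{n/2}_z$. Large real potentials which decay suitably in time are
also allowed, see D'Ancona, Pierfelice and Visciglia \cite{DPV}. Otherwise bound
states and zero energy resonances are obstructions, and one has to remove the
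former and exclude the latter. This was done for time-independent potentials by
Rodnianski and Schlag \cite{RS}, and for time-periodic potentials in the scaling
critical class $L^{n/2}_zL^\infty_t$ by Goldberg \cite{Goldberg}. Other
structured forms of time dependence are treated in
\cite{Beceanu,BS,Soffer-Wu}. For general time dependence, Marzuola, Metcalfe and
Tataru \cite{MMT} obtained global estimates modulo a spatially localized error
term. We refer to \cite{Schlag} for a discussion of the difficulties of the
general problem.

From now on $Q$ is a real, non-degenerate, {\em indefinite} quadratic form on
$\RR^n$, and
$$
P=Q(D),\qquad D=-i\pa_z,\qquad U(t)=e^{-itP}.
$$
The free Strichartz estimates are the same as in the elliptic case. Kenig, Ruiz
and Sogge \cite{KRS} proved that $(P-\lambda)^{-1}:L^{2_*}\to L^{2^*}$ is bounded
uniformly in $\lambda$, and Jeong, Kwon and Lee \cite{JKL} found the optimal
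range of exponents. These results handle small perturbations. For large
perturbations, including variable metrics, there are the smoothing estimates of
Kenig, Ponce, Rolvung and Vega \cite{KPRV} and the Strichartz estimates of Taira
\cite{Taira}, which are local in time. We are not aware of earlier global
Strichartz estimates for general large potentials that do not decay in time.

Our main theorem says that in indefinite signature {\em the obstructions of the
elliptic theory never occur}, however the potential depends on time. We write
$\cU(t,s)$ for the unitary propagator of $i\pa_t-P-V$; its construction is
recalled in Section~\ref{sec:background}.

\begin{thm}\label{thm:main}
Let $n\geq3$, and let $V$ be real and measurable, with
$$
|V(t,z)|\leq W(z),\qquad W\in L^{n/2}(\RR^n).
$$
Then for $f\in L^2$ and $G\in N(\RR)$ the solution of
\begin{equation}\label{eq:linear}
(i\pa_t-P-V)u=G
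\end{equation}
with $u(0)=f$ satisfies
\begin{equation}\label{eq:main}
\|u\|_{S(\RR)}\leq C\exp\big(C\|W\|_{n/2}^{n/2}\big)
\big(\|f\|_2+\|G\|_{N(\RR)}\big),
\end{equation}
where $C$ depends only on $Q$. Moreover, the strong limits
$$
\Omega_\pm=\lim_{t\to\pm\infty}\cU(0,t)U(t)
$$
exist and are unitary on $L^2$.
\end{thm}

\begin{rem}\label{rem:sharp}
The decay hypothesis is sharp. There are smooth real time-independent potentials
$V=O(\jz^{-2})$, $\jz=(1+|z|^2)^{1/2}$, for which $P+V$ has an $L^2$
eigenfunction. Thus $L^{n/2}$ cannot be replaced by weak $L^{n/2}$, or by $L^p$
with $p>n/2$.

Also, the best constant in \eqref{eq:main} can be as large as
$\exp(c\|W\|_{n/2}^{1/2})$. We do not determine the optimal power of
$\|W\|_{n/2}$. Both examples are in Section~\ref{subsec:examples}.
\end{rem}

If $V$ is independent of $t$, then $\cU(t,s)=e^{-i(t-s)H}$ with $H$
self-adjoint. We use $H$ as the realization of $P+V$; for bounded $V$ it is the
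operator sum.

\begin{cor}\label{cor:stationary}
Let $n\geq3$ and let $V\in L^{n/2}(\RR^n)$ be real. Then $H$ is unitarily
equivalent to $P$, so its spectrum is $\RR$ and is purely absolutely continuous.
For $f\in L^2\cap L^{2_*}$,
$$
\sup_{\lambda\in\Cx\setminus\RR}\|(H-\lambda)^{-1}f\|_{2^*}
\leq C\exp\big(C\|V\|_{n/2}^{n/2}\big)\|f\|_{2_*}.
$$
\end{cor}

In two dimensions the endpoint estimate is not available, and we prove the
following.

\begin{thm}\label{thm:2d}
Let $n=2$, and let $V$ be real and measurable with
$|V(t,z)|\leq C_V\jz^{-2-\delta}$, $\delta>0$. If $\frac1q+\frac1r=\frac12$ and
$2\leq r<\infty$, then
$$
\|\cU(t,0)f\|_{L^q(\RR;L^r)}\leq C(Q,C_V,\delta,r)\|f\|_2.
$$
\end{thm}

We turn to nonlinear equations. Ghidaglia and Saut \cite{GS:Nonexistence} showed
by virial identities that non-elliptic equations with local nonlinearities have
no localized traveling waves, which suggests that large solutions should
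disperse. For the cubic equation in the plane, a profile decomposition was
obtained by Dodson, Marzuola, Pausader and Spirn \cite{DMPS}. Scattering for all
$L^2$ data is known for the defocusing Davey--Stewartson II equation, by the work
of Nachman, Regev and Tataru \cite{NRT}, which uses complete integrability. We
consider the Hartree equation
\begin{equation}\label{eq:Hartree}
(i\pa_t-P)u=(w*|u|^2)u.
\end{equation}
In the elliptic case, scattering for all data requires a repulsivity condition on
$w$, since attractive interactions can produce solitons; see Ginibre and Velo
\cite{GV}, and \cite{MMRZ} for the mass critical interaction. In indefinite
signature no such condition is needed.

\begin{thm}\label{thm:Hartree}
Let $n\geq3$ and let $w\in L^{n/2}(\RR^n)$ be real. For every $u(0)\in L^2$, the
solution of \eqref{eq:Hartree} is global and satisfies
$$
\|u\|_{S(\RR)}\leq C(Q,w,\|u(0)\|_2).
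$$
There are $u_\pm\in L^2$ with $\|u(t)-U(t)u_\pm\|_2\to0$ as $t\to\pm\infty$, and
every element of $L^2$ occurs as $u_+$, and as $u_-$.
\end{thm}

\begin{rem}\label{rem:Hartree-sharp}
No symmetry or additional regularity of the data is assumed. The decay of $w$ is
again sharp: for some real even $w=O(\jz^{-2})$, \eqref{eq:Hartree} has a
non-zero stationary $L^2$ solution, see Section~\ref{subsec:examples}. The bound
in the theorem comes from a compactness argument and is not explicit. Local
nonlinearities, such as $|u|^2u$, are not covered.
\end{rem}

All of the proofs rest on one observation. Suppose that $x$ is a linear coordinate
whose differential is null for $Q$. Then $U(t)$ moves each frequency in the $x$
direction by an {\em exact translation}. We solve for the left-moving part of $u$
forward in time, and for the right-moving part backward in time. The result is a
representation of $u$ in the half-space $x>c$ that involves only the source in
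that half-space and the values of $u$ there at the two ends of the time interval.
The equation thus becomes a Volterra equation {\em in $x$}, and a large potential
can be crossed in finitely many thin slabs. The price is that $u$ appears on the
right hand side at both ends of the time interval, but conservation of mass
controls these terms.

\begin{rem}
Several ingredients have precedents. Advancing through thin slabs on which an
$L^{n/2}$ potential is small is the unique continuation argument of \cite{KRS}.
Estimates by the data at two times, with exponential weights in one variable, were
used for unique continuation by Kenig, Ponce and Vega \cite{KPV} and by Ionescu
and Kenig \cite{IK}; see \cite{BCF,Jensen} for non-elliptic unique continuation.
Erdo\u{g}an, Goldberg and Schlag \cite{EGS} exploited an approximate Volterra
structure of the elliptic resolvent at high energy. The reduction of
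Theorem~\ref{thm:Hartree} to a compact solution follows the method of Bourgain
\cite{Bourgain} and Kenig and Merle \cite{KM}, in the form of \cite{TVZ}.
\end{rem}

Section~\ref{sec:background} collects standard facts. In
Section~\ref{sec:half-space} we prove the half-space estimate, and note that it
gives global exterior estimates for arbitrary compactly supported perturbations.
Section~\ref{sec:slabs} contains the slab argument and the proof of
Theorem~\ref{thm:main}. In Section~\ref{sec:Hartree} we treat the Hartree
equation, where the new issue is that the potential moves along an unknown path.
Finally, Section~\ref{sec:2d} deals with dimension two.

\section{Background}\label{sec:background}

Since $Q$ is indefinite, after a linear change of variables we have
$z=(x,y,z')\in\RR\times\RR\times\RR^{n-2}$, with dual variables
$(\xi,\eta,\zeta')$, and
\begin{equation}\label{eq:null-coords}
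P=D_xD_y+Q'(D_{z'}),
\end{equation}
where $Q'$ is non-degenerate. Any function $\nu\cdot z$ with $\nu\neq0$,
$Q(\nu)=0$, can serve as $x$: complete $\nu$ to a hyperbolic pair, and add a basis
of its $Q$-orthogonal complement. We use these coordinates except in
Section~\ref{subsec:examples}.

For $\pm t>0$, $U(t)$ is convolution with
\begin{equation}\label{eq:kernel}
c_\pm|t|^{-n/2}e^{iQ^\sharp(z)/t},
\end{equation}
where $Q^\sharp$ is a real quadratic form. Hence \cite{KT} applies. It gives
$\|U(t)f\|_{L^q L^r}\leq C\|f\|_2$ for all {\em admissible} $(q,r)$, meaning
$\frac2q+\frac nr=\frac n2$, $q\geq2$, $2\leq r<\infty$. For $n\geq3$, $t_0\in I$
and $F\in N(I)$ it also shows that
\begin{equation}\label{eq:Duhamel}
u(t)=U(t-t_0)u(t_0)-i\int_{t_0}^tU(t-s)F(s)\,ds
\end{equation}
satisfies
\begin{equation}\label{eq:Strichartz}
\|u\|_{S(I)}\leq C\big(\|u(t_0)\|_2+\|F\|_{N(I)}\big),
\end{equation}
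with $C$ independent of $I$. Solutions of $(i\pa_t-P)u=F$ are always understood
in the sense of \eqref{eq:Duhamel}. We give $S(I)$ the maximum of its two norms,
so that it controls all admissible norms and
$|\int_I\langle F,u\rangle\,dt|\leq\|F\|_{N(I)}\|u\|_{S(I)}$.

Solutions obey the mass identity
\begin{equation}\label{eq:mass}
\|u(t)\|_2^2-\|u(t_0)\|_2^2=2\im\int_{t_0}^t\langle F,u\rangle\,ds.
\end{equation}
For $F\in L^1L^2$ this follows by differentiating $\|U(-t)u(t)\|_2^2$, and in
general by density and \eqref{eq:Strichartz}.

By H\"older's inequality,
$\|Vu\|_{N(I)}\leq\|V\|_{L^\infty L^{n/2}}\|u\|_{S(I)}$. If $|V|\leq W\in L^{n/2}$,
then for each $L>0$ the norm of $V:S(I)\to N(I)$ is at most
$\|W\one_{W>L}\|_{n/2}+L|I|$. So \eqref{eq:linear} can be solved by contraction on
intervals of a fixed length, and it has a unique solution with given data which
lies in $S(I)$ for all compact $I$. For real $V$ and $G=0$, \eqref{eq:mass} shows
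that the solution operators $\cU(t,s)$ are unitary. When $n=2$ our potentials are
bounded, and the same holds with $S(I)$ replaced by $C(I;L^2)\cap L^q(I;L^r)$.

Lastly, let $\cG$ be the group of unitary operators
$f\mapsto e^{i\theta}e^{i\zeta_0\cdot z}f(z-z_0)$. If $g\in\cG$, then
$U(t)gU(-t)\in\cG$, and the Galilean transformation
\begin{equation}\label{eq:Galilei}
u(t)\mapsto U(t)gU(-t)u(t)
\end{equation}
commutes with $i\pa_t-P$ and preserves all $L^qL^r$ norms.

\section{Half-space estimate}\label{sec:half-space}

The first step toward the main theorem is a Strichartz estimate in which every
term is restricted to a null half-space.

\begin{prop}\label{prop:half-space}
Let $n\geq3$. There is $C_0\geq1$, depending only on $Q$, with the following
property. Let $I=[a,b]$, let $\ell$ be an affine function of $t$, and let $\chi$
be the characteristic function of $\{x-\ell(t)>c\}$, where $c\in[-\infty,\infty)$.
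If $u\in S(I)$ and $(i\pa_t-P)u=F\in N(I)$, then
\begin{equation}\label{eq:half-space}
\|\chi u\|_{S(I)}\leq
C_0\big(\|(\chi u)(a)\|_2+\|(\chi u)(b)\|_2+\|\chi F\|_{N(I)}\big).
\end{equation}
\end{prop}

\begin{rem}
There is no term on the boundary $x=\ell(t)+c$. The classical counterpart is that
a free particle which is in the half-space at some time in $I$ is also there at
$t=a$ or at $t=b$. For null half-spaces this remains exactly true for waves.
\end{rem}

Let $\Pi_\pm$ be the Fourier multipliers with symbols $\one_{\pm\eta>0}$. They
commute with $U(t)$, and by the M.~Riesz theorem they are bounded on $L^p$ for
$1<p<\infty$. The next lemma, and the representation formula that follows it, hold
for all $n\geq2$.

\begin{lemma}\label{lemma:support}
If $f\in H^{-1}(\RR^n)$ vanishes in $\{x>c\}$, then so do $U(t)\Pi_-f$ for
$t\geq0$, and $U(t)\Pi_+f$ for $t\leq0$.
\end{lemma}

\begin{proof}
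Convolving with an approximate identity supported in $\{x<0\}$, we may assume that
$f\in L^2$. Let $\tilde f$ be its Fourier transform in $(y,z')$. By
\eqref{eq:null-coords}, the corresponding transform of $U(t)\Pi_\pm f$ is
\begin{equation}\label{eq:transport}
\one_{\pm\eta>0}\,e^{-itQ'(\zeta')}\tilde f(x-t\eta,\eta,\zeta').
\end{equation}
In both cases of the lemma $t\eta\leq0$, so $x>c$ implies $x-t\eta>c$.
\end{proof}

Suppose that $u\in C(I;L^2)$ and $(i\pa_t-P)u=F\in L^1(I;H^{-1})$. Apply $\Pi_-$
to \eqref{eq:Duhamel} with $t_0=a$, apply $\Pi_+$ to it with $t_0=b$, and add.
This gives
\begin{equation}\label{eq:representation}
u(t)=U(t-a)\Pi_-u(a)+U(t-b)\Pi_+u(b)+EF(t),\qquad t\in I,
\end{equation}
where
\begin{equation}\label{eq:E}
EF(t)=-i\int_a^tU(t-s)\Pi_-F(s)\,ds+i\int_t^bU(t-s)\Pi_+F(s)\,ds.
\end{equation}
Here $\Pi_-$ is only propagated forward and $\Pi_+$ only backward. By
Lemma~\ref{lemma:support}, {\em the right hand side of \eqref{eq:representation}
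is unchanged in $\{x>c\}$ if $u(a)$, $u(b)$ and $F$ are modified in
$\{x\leq c\}$.}

\begin{proof}[Proof of Proposition~\ref{prop:half-space}]
If $\ell$ has slope $\alpha$, the Galilean transformation
$$
u\mapsto e^{-i\alpha y}u(t,x+\alpha t,y,z')
$$
reduces us to $\ell=0$, after changing $c$. Since $L^{2_*}\subset H^{-1}$, we have
$F\in L^1(I;H^{-1})$, and therefore
$$
\chi u=\chi\big(U(t-a)\Pi_-\chi u(a)+U(t-b)\Pi_+\chi u(b)+E(\chi F)\big).
$$
Now use \eqref{eq:Strichartz} with $t_0=a$ and with $t_0=b$, and the boundedness
of $\Pi_\pm$ on $L^2$ and $L^{2_*}$.
\end{proof}

Before adding a potential, we record what \eqref{eq:representation} gives for
compactly supported perturbations. The following applies to every mass conserving
evolution which is free outside a ball. Inside the ball there may be obstacles,
trapping metrics or nonlinear terms.

\begin{cor}\label{cor:exterior}
Let $n\geq2$ and let $(q,r)$ be admissible. There are $\kappa=\kappa(Q)$ and
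$C=C(Q,q)$ such that every $u\in C_b(\RR;L^2(\{|z|>R\}))$ which solves
$(i\pa_t-P)u=0$ as a distribution on $\RR\times\{|z|>R\}$ satisfies
$$
\|u\|_{L^q(\RR;L^r(\{|z|>\kappa R\}))}\leq C\sup_t\|u(t)\|_{L^2(\{|z|>R\})}.
$$
\end{cor}

\begin{proof}
Let $\theta(z)\in[0,1]$ be smooth, $0$ near $\{|z|\leq R\}$ and $1$ for
$|z|\geq2R$. Then $(i\pa_t-P)\theta u=-[P,\theta]u$ lies in $C(\RR;H^{-1})$ and is
supported in $|z|\leq2R$. Let $\nu$ be a unit null vector of $Q$. Applying
\eqref{eq:representation} to $\theta u$ with $x=\nu\cdot z$, we see that on
$I\times\{\nu\cdot z>2R\}$ the function $u$ {\em equals} a free solution whose
$L^2$ norm is at most $\|\theta u(a)\|_2+\|\theta u(b)\|_2$. This gives the
estimate on that half-space, uniformly in $I$. The null vectors span $\RR^n$, so
finitely many such half-spaces cover $\{|z|>\kappa R\}$ for a suitable $\kappa$.
\end{proof}

\section{Null slabs and proof of the main theorem}\label{sec:slabs}

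\subsection{The slab estimate}
In this section and the next, $n\geq3$, and we set
$$
\ep_0=(2C_0)^{-1}.
$$
We state the estimate on a half-space, which is more than Theorem~\ref{thm:main}
requires, because this form is needed in Section~\ref{sec:Hartree}.

\begin{prop}\label{prop:slabs}
Let $I=[a,b]$, let $\ell$ be affine, and let
$\infty>c_1>\dots>c_K\geq-\infty$. Let $\chi_k$ be the characteristic function of
$\{x-\ell(t)>c_k\}$, and $\chi_0=0$. Suppose that $V\in L^\infty(I;L^{n/2})$
satisfies
\begin{equation}\label{eq:slab-small}
\|(\chi_k-\chi_{k-1})V\|_{L^\infty(I;L^{n/2})}\leq\ep_0,\qquad k=1,\dots,K.
\end{equation}
Then every solution $u\in S(I)$ of \eqref{eq:linear} satisfies
$$
\|\chi_Ku\|_{S(I)}\leq
2^KC_0\big(\|(\chi_Ku)(a)\|_2+\|(\chi_Ku)(b)\|_2+\|G\|_{N(I)}\big).
$$
\end{prop}

\begin{proof}
Let $B$ be the sum in parentheses, and let $m_k=\|\chi_ku\|_{S(I)}<\infty$. We have
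$\chi_kVu=\sum_{j\leq k}(\chi_j-\chi_{j-1})V\chi_ju$. So \eqref{eq:half-space}
with $F=Vu+G$, together with \eqref{eq:slab-small}, gives
\begin{equation}\label{eq:recursion}
m_k\leq C_0B+\frac12\sum_{j=1}^km_j.
\end{equation}
Thus $m_k\leq2C_0B+\sum_{j<k}m_j$, and $m_k\leq2^kC_0B$ follows by induction.
\end{proof}

\subsection{Proof of the main theorem from the slab estimate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The function $c\mapsto\int_{x>c}W^{n/2}$ is continuous and monotone. Hence
\eqref{eq:slab-small} can be arranged on all of $\RR_t$ with $\ell=0$,
$c_K=-\infty$ and
$$
K\leq1+(\|W\|_{n/2}/\ep_0)^{n/2}.
$$
Let $\Lambda=2^KC_0$ and $t_0\in I=[a,b]$. Since $V$ is real, it does not
contribute to \eqref{eq:mass}, so both $\|u(a)\|_2$ and $\|u(b)\|_2$ are at most
$\|u(t_0)\|_2+(2\|G\|_{N(I)}\|u\|_{S(I)})^{1/2}$. Proposition~\ref{prop:slabs}
now yields
$$
\|u\|_{S(I)}\leq2\Lambda\|u(t_0)\|_2+(\Lambda+4\Lambda^2)\|G\|_{N(I)}
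+\frac12\|u\|_{S(I)}.
$$
Absorbing the last term,
\begin{equation}\label{eq:main-I}
\|u\|_{S(I)}\leq4\Lambda\|u(t_0)\|_2+10\Lambda^2\|G\|_{N(I)}.
\end{equation}
Taking $t_0=0$ and letting $I$ increase to $\RR$ proves \eqref{eq:main}.

If $u=\cU(t,0)f$, then $Vu\in L^2(\RR;L^{2_*})$ by \eqref{eq:main}. By
\eqref{eq:Duhamel} and \eqref{eq:Strichartz}, $U(-t)\cU(t,0)f$ therefore converges
as $t\to\pm\infty$. In the other direction, $U(t)f-\cU(t,t_1)U(t_1)f$ vanishes at
$t_1$ and solves \eqref{eq:linear} with $G=-VU(t)f$. By \eqref{eq:main-I},
$$
\|\cU(0,t_2)U(t_2)f-\cU(0,t_1)U(t_1)f\|_2
\leq10\Lambda^2\|W\|_{n/2}\|U(t)f\|_{L^2([t_1,t_2];L^{2^*})},
$$
which tends to $0$ as $t_1,t_2\to\pm\infty$. So the unitary operators
$\cU(0,t)U(t)$ and their inverses both converge strongly, and the limits
$\Omega_\pm$ are unitary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stationary}]
The definition of $\Omega_+$ gives $e^{-itH}\Omega_+=\Omega_+U(t)$, which is the
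unitary equivalence. Let $\im\lambda>0$. The solution of \eqref{eq:linear} with
$G=e^{-it\lambda}f$ and $u(a)=0$ is
$$
-i\int_a^te^{-i(t-s)H}e^{-is\lambda}f\,ds,
$$
and it converges in $L^2$ to $-e^{-it\lambda}(H-\lambda)^{-1}f$ as $a\to-\infty$.
Apply \eqref{eq:main-I} on $[a,0]$ with $t_0=a$, use Fatou's lemma, and cancel the
factor $\|e^{t\im\lambda}\|_{L^2((-\infty,0])}$. For $\im\lambda<0$, reverse the
direction of time.
\end{proof}

\subsection{Examples}\label{subsec:examples}
We verify Remarks~\ref{rem:sharp} and \ref{rem:Hartree-sharp}, using coordinates in
which $Q(\zeta)=\sum e_j\zeta_j^2$, $e_j=\pm1$. Let $e_*=\sum e_j$.

First let $\phi=\jz^{-m}$ with $m=n+3$. Then $(P+V)\phi=0$ for
$$
V=-me_*\jz^{-2}+m(m+2)Q(z)\jz^{-4}=O(\jz^{-2}).
$$
This $\phi$ is also a stationary solution of \eqref{eq:Hartree} if $w*\phi^2=V$.
To find such a $w$, recall that the Fourier transform of $\jz^{-s}$, $s>0$, is the
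Bessel kernel $B_s=c_s|\zeta|^{(s-n)/2}K_{(n-s)/2}(|\zeta|)>0$. In
$|\zeta|\geq1$, $e^{|\zeta|}B_s$ is an elliptic symbol of order $(s-n-1)/2$. Put
$\hat w=\hat V/B_{2m}$, which is real and even, and let $\theta\in C_c^\infty$ be
$1$ on the unit ball. As $\hat V$ is a linear combination of $B_2$ and
$Q(\pa)B_4$, the function $(1-\theta)\hat w$ is a symbol of order $2-m=-n-1$. Its
inverse Fourier transform is therefore bounded and rapidly decreasing. Also
$\theta/B_{2m}\in C_c^{n+5}$, so the inverse transform of $\theta\hat w$ is the
convolution of $V$ with an $O(\jz^{-n-5})$ function. Hence $w=O(\jz^{-2})$.

Next, for small $h>0$ let
$$
\phi_h=(\pi h)^{-n/4}e^{-|z|^2/(2h)},\qquad V_h=h^{-2}Q(z)\one_{|z|<1}.
$$
Since $(P+h^{-2}Q(z))\phi_h=e_*h^{-1}\phi_h$, we have
$\|(P+V_h-e_*h^{-1})\phi_h\|_2\leq Ce^{-1/(4h)}$. The solution with data $\phi_h$
thus satisfies $|\langle u(t),\phi_h\rangle|\geq\frac12$ for
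$|t|\leq ce^{1/(4h)}$. As $\|\phi_h\|_{2_*}\leq C$, this gives
$\|u\|_{S(\RR)}\geq ce^{1/(8h)}$, while $\|V_h\|_{n/2}=Ch^{-2}$.

\section{The Hartree setting}\label{sec:Hartree}

\subsection{Proof of Theorem~\ref{thm:Hartree} from the existence of a compact
solution}
Let
$$
T(f_1,f_2,f_3)=\big(w*(f_1\overline{f_2})\big)f_3,\qquad \cN(f)=T(f,f,f),
$$
and let $Z(I)=L^3(I;L^r)$ with $\frac1r=\frac12-\frac2{3n}$. The pair $(3,r)$ is
admissible. By Young's inequality,
$\|w*(f_1\overline{f_2})\|_{3n/2}\leq\|w\|_{n/2}\|f_1\|_r\|f_2\|_r$, so
\begin{equation}\label{eq:trilinear}
\|T(u_1,u_2,u_3)\|_{L^1(I;L^2)}\leq\|w\|_{n/2}\prod_j\|u_j\|_{Z(I)}.
\end{equation}
For bounded $w$ we also have
\begin{equation}\label{eq:trilinear-bounded}
\|T(f_1,f_2,f_3)\|_2\leq\|w\|_\infty\prod_j\|f_j\|_2.
\end{equation}
Write $w$ as the sum of a function which is small in $L^{n/2}$ and a bounded one.
These estimates then give a local solution of \eqref{eq:Hartree}, unique in
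$S(I)$, on an interval whose length depends only on $w$ and the mass
$\|u(0)\|_2^2$. The mass is conserved by \eqref{eq:mass}, so the solution is
global. Since $\cN(gf)=g\cN(f)$ for $g\in\cG$, the transformations
\eqref{eq:Galilei} preserve the set of solutions.

We need the following standard consequences of \eqref{eq:Strichartz} and
\eqref{eq:trilinear}. Here $u$ denotes a solution, and $t_0\in I$.
\begin{enumerate}
\item\label{it:scatter}
If $\|u\|_{Z(\RR)}<\infty$, then
$\|u\|_{S(\RR)}\leq C(\|u(0)\|_2+\|u\|_{Z(\RR)}^3)$, and $U(-t)u(t)$ converges in
$L^2$ as $t\to\pm\infty$.
\item\label{it:small}
If $\|U(t-t_0)u(t_0)\|_{Z(I)}$ is sufficiently small, then $\|u\|_{Z(I)}$ is at
most twice this number.
\item\label{it:wave}
For $\phi\in L^2$ and $\tau\in[-\infty,\infty]$ there is a solution $v$ with
$U(-t)v(t)\to\phi$ in $L^2$ as $t\to\tau$.
\item\label{it:stability}
Suppose that $\|\tilde u\|_{Z(I)}\leq B$ and that
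$$
\|u(t_0)-\tilde u(t_0)\|_2+\|(i\pa_t-P)\tilde u-\cN(\tilde u)\|_{L^1(I;L^2)}
$$
is sufficiently small in terms of $B$. Then $\|u\|_{Z(I)}\leq B+1$.
\end{enumerate}
Indeed, (\ref{it:scatter}) is immediate, and (\ref{it:small}) and (\ref{it:wave})
follow by contraction in $Z$, in the latter case on a neighborhood of $\tau$. For
(\ref{it:stability}), cut $I$ into $O(1+B^3)$ intervals on which the $Z$ norm of
$\tilde u$ is small, and estimate $u-\tilde u$ on these in turn by a continuity
argument.

Let
$$
A(M)=\sup\{\|u\|_{Z(\RR)}:\ u\ \text{solves \eqref{eq:Hartree}},\
\|u(0)\|_2^2\leq M\}.
$$
By (\ref{it:scatter}) and (\ref{it:wave}), it suffices to show that $A(M)<\infty$
for all $M$. In Section~\ref{subsec:compact} we prove:

\begin{prop}\label{prop:compact}
Suppose that $A(M)=\infty$ for some $M$. Then there is a solution $u$ with
$\|u\|_{Z(\RR)}=\infty$ such that for every sequence $t_k\in\RR$ there are
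$g_k\in\cG$ for which $g_ku(t_k)$ has a subsequence converging in $L^2$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:Hartree} given
Proposition~\ref{prop:compact}]
Suppose that $u$ is as in the proposition. Let $M>0$ be its mass and
$V=w*|u|^2$. Let $X(t)$ be the least number such that
$\int_{x<X(t)}|u(t)|^2=M/2$. The function $X$ is locally bounded, since $u$ is
continuous in $L^2$. Moreover,
\begin{equation}\label{eq:tight}
\omega(R)=\sup_t\|\one_{|x-X(t)|>R}\,u(t)\|_2\to0\quad\text{as}\ R\to\infty.
\end{equation}
To see this, note that any sequence $|u(t_k)|^2$ has a subsequence which converges
in $L^1$ after translations, and that a convergent sequence in $L^1$ of densities
of mass $M$ has uniformly small tails and bounded medians.

By Minkowski's inequality, for all $t$ and $c$,
\begin{align*}
\|\one_{|x-X(t)|>2R}V(t)\|_{n/2}&\leq
\omega(R)^2\|w\|_{n/2}+M\|\one_{|x|>R}\,w\|_{n/2},\\
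\|\one_{c<x<c+\beta}V(t)\|_{n/2}&\leq M\sup_{c'}\|\one_{c'<x<c'+\beta}\,w\|_{n/2}.
\end{align*}
We can thus fix $R_0$ and $\beta>0$ such that $\omega(R_0)^2\leq M/2$ and
\begin{equation}\label{eq:V-small}
\|\one_{|x-X(t)|>R_0}V(t)\|_{n/2}\leq\ep_0,\qquad
\|\one_{c<x<c+\beta}V(t)\|_{n/2}\leq\ep_0
\end{equation}
for all $t$ and $c$.

Given $I=[a,b]$, let $\ell$ be the affine function with $\ell(a)=X(a)$ and
$\ell(b)=X(b)$. {\em We first show that $|X-\ell|$ is bounded on $I$ by a constant
independent of $I$.} Let $d=\sup_I(X-\ell)<\infty$, and choose $t_*\in I$ with
$X(t_*)-\ell(t_*)>d-1$. We may assume that $d>R_0+1$. Let $\chi$ be the
characteristic function of
$$
\{x-\ell(t)>d-R_0-1\}.
$$
This half-space is the union of $\{x-\ell(t)>d+R_0\}$, where $x>X(t)+R_0$, and of
$\lceil(2R_0+1)/\beta\rceil$ slabs of width at most $\beta$. By
\eqref{eq:V-small}, Proposition~\ref{prop:slabs} applies to it, with a number
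$K_0$ of pieces that is independent of $I$ and $d$. At time $t_*$ the half-space
contains $\{|x-X(t_*)|\leq R_0\}$. At the times $t=a$ and $t=b$ it is
$\{x-X(t)>d-R_0-1\}$. Therefore
$$
(M/2)^{1/2}\leq\|(\chi u)(t_*)\|_2\leq2^{K_0+1}C_0\,\omega(d-R_0-1).
$$
By \eqref{eq:tight}, this bounds $d$ independently of $I$. The reflection
$(x,y)\mapsto(-x,-y)$ preserves $P$, so the same argument bounds
$\sup_I(\ell-X)$. Thus $|X-\ell|\leq d_0$ on $I$, with $d_0$ independent of $I$.

{\em We now apply Proposition~\ref{prop:slabs} again, this time on the whole
space.} Use the two half-spaces $\{\pm(x-\ell(t))>d_0+R_0\}$, and cut the strip
between them into slabs of width at most $\beta$. By \eqref{eq:V-small}, each piece
satisfies \eqref{eq:slab-small}, and the number $K_1$ of pieces is independent of
$I$. Hence
$$
\|u\|_{Z(I)}\leq\|u\|_{S(I)}\leq2^{K_1+1}C_0M^{1/2}
$$
for every compact $I$, contradicting $\|u\|_{Z(\RR)}=\infty$.
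\end{proof}

\subsection{Weakly null sequences}
Proposition~\ref{prop:compact} involves neither dilations nor the non-compact
orthogonal group of $Q$, although both preserve the free Strichartz norms. The
reason is the following lemma: the interaction only detects concentration at unit
scale in phase space.

\begin{lemma}\label{lemma:vanishing}
Let $\phi_k$ be bounded in $L^2$, and suppose that for every $f\in L^2$,
\begin{equation}\label{eq:vanishing}
\sup_{g\in\cG,\ s\in\RR}|\langle U(s)\phi_k,gf\rangle|\to0.
\end{equation}
Then $\cN(U(t)\phi_k)\to0$ in $L^1(\RR;L^2)$.
\end{lemma}

\begin{proof}
We may assume that $\|\phi_k\|_2\leq1$ and, by \eqref{eq:trilinear}, that $w$ is
continuous and supported in a ball $B(0,R)$. Put
$$
h_k(t)=\big\|w*|U(t)\phi_k|^2\big\|_{3n/2},\qquad
\mu_k(t)=\sup_{z_0}\|\one_{B(z_0,R)}U(t)\phi_k\|_2^2.
$$
By H\"older's inequality it suffices to show that $h_k\to0$ in $L^{3/2}(\RR)$.
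Since $\frac n{n-2}\leq\frac{3n}2$, Young's inequality gives
$h_k(t)\leq C\|U(t)\phi_k\|_{2^*}^2$, so $h_k$ is bounded in $L^1(\RR)$.
Interpolating between $L^1$ and $L^\infty$ in $z$ gives
$h_k\leq C\mu_k^{1-2/(3n)}\leq C$. So it suffices to show that for each $\ep>0$
the measure of $\{t:\mu_k(t)>\ep\}$ tends to $0$.

Suppose instead that this measure is at least $\gamma>0$ along a subsequence. Fix
an integer $J>1/\ep$, and let $d=\gamma/(2J)$. For each $k$ we can choose times
$t_1,\dots,t_J$, at mutual distances at least $d$, and balls $B_1,\dots,B_J$ of
radius $R$, such that the orthogonal projections
$$
\pi_j=U(-t_j)\one_{B_j}U(t_j)
$$
satisfy $\|\pi_j\phi_k\|_2^2>\ep$. The dependence of these objects on $k$ is
suppressed.

We claim that $\|\pi_i\pi_j\phi_k\|_2\to0$ for $i\neq j$. Let $s=t_i-t_j$ and
$f_\lambda=\one_{B(0,R)}e^{-i\lambda Q^\sharp}$. Expanding the phase in
\eqref{eq:kernel} about the center of $B_j$ gives
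$$
\|U(s)\one_{B_j}U(t_j)\phi_k\|_\infty
\leq Cd^{-n/2}\sup_{g\in\cG}|\langle U(t_j)\phi_k,gf_{1/s}\rangle|.
$$
The set $\{f_\lambda:|\lambda|\leq1/d\}$ is compact in $L^2$, and
\eqref{eq:vanishing} holds uniformly on compact sets. So the right hand side tends
to $0$, and integrating over $B_i$ proves the claim.

Let $\Sigma_k=\sum_j\|\pi_j\phi_k\|_2^2$. By the claim,
$$
\Sigma_k=\Big\langle\sum_j\pi_j\phi_k,\phi_k\Big\rangle
\leq\Big\|\sum_j\pi_j\phi_k\Big\|_2=(\Sigma_k+o(1))^{1/2}.
$$
Thus $\limsup\Sigma_k\leq1$, contradicting $\Sigma_k>J\ep>1$.
\end{proof}

The second lemma says that a weakly null sequence of solutions does not interact
with a fixed function.

\begin{lemma}\label{lemma:decoupling}
Let $v_k$ be solutions of \eqref{eq:Hartree} with bounded masses and bounded
$Z(\RR)$ norms. Suppose that $\tau_k\to\tau\in[-\infty,\infty]$ and
$U(-\tau_k)v_k(\tau_k)\rightharpoonup0$ in $L^2$. Then for every $v\in S(\RR)$,
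$$
\|\cN(v+v_k)-\cN(v)-\cN(v_k)\|_{L^1(\RR;L^2)}\to0.
$$
\end{lemma}

\begin{proof}
{\em We first show that $v_k\to0$ in $L^2_\loc(\RR^{1+n})$}; it suffices to do so
along a subsequence of any given subsequence.

If $\Gamma\subset\RR^{1+n}$ is compact, the map $L:f\mapsto U(t)f|_\Gamma$ from
$L^2(\RR^n)$ to $L^2(\Gamma)$ is compact. Indeed, $LL^*$ has the operator valued
kernel $\one_\Gamma U(t-s)\one_\Gamma$. The part with $|t-s|<\ep$ has norm at most
$2\ep$, and the rest is Hilbert--Schmidt by \eqref{eq:kernel}.

Let $\psi_k(t)=U(-t)v_k(t)$. Split $w$ into a small and a bounded part. Then
\eqref{eq:trilinear} and \eqref{eq:trilinear-bounded} show that the functions
$\psi_k:\RR\to L^2$ have a common modulus of continuity. Along a subsequence,
therefore, $\psi_k(t)\rightharpoonup\psi(t)$ for every $t$, with
$\psi\in C_b(\RR;L^2)$. Let $v_\infty(t)=U(t)\psi(t)$. Approximating $\psi_k-\psi$
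by step functions of $t$ and using the compactness of $L$, we get $v_k\to v_\infty$
in $L^2_\loc$. By Fatou's lemma, $v_\infty\in Z(\RR)$.

Furthermore, $\cN(v_k)\to\cN(v_\infty)$ in $L^1(I;L^2(B))$ for every compact $I$
and every ball $B$. For $w\in C_c$ this follows from \eqref{eq:trilinear-bounded},
as only a compact set is involved, and in general from \eqref{eq:trilinear} by
approximation. As $\cN(v_k)$ is bounded in $L^1L^2$, we can pass to the weak limit
in Duhamel's formula. Thus $v_\infty$ is a solution.

For $f\in L^2$, Duhamel's formula and the reality of $w$ give
\begin{align*}
|\langle\psi_k(t)-\psi_k(\tau_k),f\rangle|
&=\Big|\int_{\tau_k}^t\big\langle v_k(s),T(v_k(s),v_k(s),U(s)f)\big\rangle\,ds\Big|\\
&\leq C\|U(\cdot)f\|_{Z(I_k)},
\end{align*}
where $I_k$ is the interval between $\tau_k$ and $t$. Letting $k\to\infty$, and
then $t\to\tau$, shows that $\psi(t)\rightharpoonup0$ as $t\to\tau$. But $\psi(t)$
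has a norm limit as $t\to\tau$, by continuity or by (\ref{it:scatter}). That limit
is thus $0$, and conservation of mass gives $v_\infty=0$.

{\em It remains to estimate the cross terms.} The difference in the statement is a
sum of six terms $T(u_1,u_2,u_3)$, each having at least one entry $v$ and at least
one entry $v_k$. By \eqref{eq:trilinear} and density we may replace $w$ by an
element of $C_c(\RR^n)$, and $v$ by an element of $C_c(\RR^{1+n})$. Each term then
involves $v_k$ only on a fixed compact set, and it tends to $0$ in $L^1L^2$ by
\eqref{eq:trilinear-bounded} and the first part of the proof.
\end{proof}

\subsection{Construction of the compact solution}\label{subsec:compact}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
Let $M_c=\sup\{M:A(M)<\infty\}$. By (\ref{it:small}) and the hypothesis,
$0<M_c<\infty$. We claim the following.

{\em Suppose that $u_k$ are solutions with $\limsup\|u_k(0)\|_2^2\leq M_c$ and}
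\begin{equation}\label{eq:both-sides}
\|u_k\|_{Z((-\infty,0])}\to\infty,\qquad\|u_k\|_{Z([0,\infty))}\to\infty,
\end{equation}
{\em infinite values being allowed. Then $g_ku_k(0)$ has a convergent subsequence
for suitable $g_k\in\cG$.}

The sequence $\phi_k=u_k(0)$ cannot satisfy \eqref{eq:vanishing}, for otherwise
Lemma~\ref{lemma:vanishing} and (\ref{it:stability}), with $\tilde u=U(t)\phi_k$,
would contradict \eqref{eq:both-sides}. So along a subsequence there are
$g_k\in\cG$ and $\tau_k\to\tau\in[-\infty,\infty]$ such that
$$
g_kU(-\tau_k)u_k(0)=\phi+\rho_k,\qquad\phi\neq0,\qquad\rho_k\rightharpoonup0.
$$
The solutions $u_k'(t)=U(t)g_kU(-t)u_k(t-\tau_k)$ satisfy
$u'_k(\tau_k)=U(\tau_k)(\phi+\rho_k)$.

Suppose that $\|\rho_k\|_2$ is bounded below by a positive number along a further
subsequence. As $\|\phi\|_2^2+\|\rho_k\|_2^2\leq M_c+o(1)$, both summands are then
at most some $M'<M_c$ for large $k$. Let $v$ be the solution given by
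(\ref{it:wave}) for $\phi$ and $\tau$, and let $v_k$ be the solution with
$v_k(\tau_k)=U(\tau_k)\rho_k$. Both have $Z(\RR)$ norm at most $A(M')<\infty$, and
$$
\|u'_k(\tau_k)-v(\tau_k)-v_k(\tau_k)\|_2\to0.
$$
By Lemma~\ref{lemma:decoupling} we can apply (\ref{it:stability}) with
$\tilde u=v+v_k$. This bounds $\|u_k'\|_{Z(\RR)}$ for large $k$, contradicting
\eqref{eq:both-sides}. Hence $\rho_k\to0$ in $L^2$.

If $\tau=+\infty$, then $\|U(t)(\phi+\rho_k)\|_{Z([\tau_k,\infty))}\to0$. By
(\ref{it:small}), the norms
$\|u_k\|_{Z([0,\infty))}=\|u'_k\|_{Z([\tau_k,\infty))}$ then tend to $0$, contrary
to \eqref{eq:both-sides}. Similarly $\tau\neq-\infty$. So $\tau$ is finite, and
$$
\big(U(\tau_k)g_kU(-\tau_k)\big)u_k(0)=U(\tau_k)(\phi+\rho_k)\to U(\tau)\phi.
$$
The operator in parentheses belongs to $\cG$, so the claim is proved.

By the definition of $M_c$ there are solutions $u_k$ of mass at most $M_c+1/k$
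whose $Z$ norm on some compact interval exceeds $2k$. After time translations they
satisfy \eqref{eq:both-sides}. By the claim and \eqref{eq:Galilei} we may assume
that $u_k(0)$ converges in $L^2$. Let $u$ be the solution whose data is the limit.
Its mass is at most $M_c$, and by (\ref{it:stability}) its $Z$ norm is infinite on
both half-lines. For any sequence $t_k$, the claim now applies to
$u(\cdot+t_k)$. This proves the proposition, and with it
Theorem~\ref{thm:Hartree}.
\end{proof}

\section{The two-dimensional case}\label{sec:2d}

We now prove Theorem~\ref{thm:2d}. Here $P=D_xD_y$, and the kernel of $U(t)$ is
$(2\pi|t|)^{-1}e^{ixy/t}$. The non-integrable factor $|t|^{-1}$ is the source of
the usual logarithmic divergence. However, \eqref{eq:transport} shows that
$\Pi_\pm$ multiplies this kernel by $\one_{\pm x/t>0}$. So if $F$ is extended by
zero outside $I$, the operator $E$ of \eqref{eq:E} is spacetime convolution with
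\begin{equation}\label{eq:E-kernel}
\frac{\one_{x<0}}{2\pi it}\,e^{ixy/t}.
\end{equation}
{\em The leading term for large $|t|$ is now odd in $t$}, so it acts as a Hilbert
transform.

Let $\sigma=\delta/4$. By interpolation with mass conservation, it suffices to
treat admissible pairs with $\max(2,4/\sigma)<r<\infty$; then $2<q<\infty$. Let
$B_R=\{|z|<R\}$. All time norms below are over a compact interval $I=[a,b]$, and
all constants are independent of $I$.

\begin{lemma}\label{lemma:2d}
If $F\in L^\infty L^2$ is supported in $I\times B_R$, then
$$
\|\one_{B_R}EF\|_{L^qL^r}\leq CR^{4/r}\|F\|_{L^qL^{r'}}.
$$
\end{lemma}

\begin{proof}
By the scaling $(t,z)\mapsto(R^2t,Rz)$ we may take $R=1$. For $|t|\leq1$,
convolution in $z$ with \eqref{eq:E-kernel} maps $L^{r'}$ to $L^r$ with norm at
most $C|t|^{-2/q}$, by interpolation of its $L^2\to L^2$ and $L^1\to L^\infty$
bounds. This is integrable since $q>2$, so Young's inequality applies.

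For $|t|>1$ and $|z|\leq2$ the kernel is $(2\pi it)^{-1}\one_{x<0}+O(t^{-2})$, and
Young's inequality handles the remainder. The main term is the composition of
$f\mapsto\one_{B_1}(\one_{x<0}*(\one_{B_1}f))$, which is bounded from $L^{r'}$ to
$L^r$, with a truncated Hilbert transform in $t$. The latter is bounded on
$L^q(\RR;L^r)$ for $1<q,r<\infty$, see \cite{BCP}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
Let $u=\cU(t,0)f$, and let $u^0$ be the sum of the first two terms on the right of
\eqref{eq:representation}. Then $u=u^0+E(Vu)$, and
$\|u^0\|_{L^qL^r}\leq C\|f\|_2$ by conservation of mass.

{\em We first prove a weighted estimate.} Let
$\|u\|_Y=\|\jz^{-\sigma}u\|_{L^qL^r}$. Decompose the input and output of $E$
dyadically in $\jz$. Since
$\sum_{j,k\geq0}2^{-\sigma(j+k)}2^{4\max(j,k)/r}<\infty$, Lemma~\ref{lemma:2d}
gives
$$
\|EF\|_Y\leq C\|\jz^\sigma F\|_{L^qL^{r'}}.
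$$
Define $p>1$ by $\frac1p=1-\frac2r$, and let
$W_1=C_V\jz^{2\sigma-2-\delta}\in L^p$. For $\chi_k=\one_{x>c_k}$ as in
Proposition~\ref{prop:slabs}, Lemma~\ref{lemma:support} gives
$\chi_ku=\chi_k(u^0+E(\chi_kVu))$. By H\"older's inequality,
$$
\|\chi_ku\|_Y\leq C_1\|f\|_2
+C_1\sum_{j=1}^k\|(\chi_j-\chi_{j-1})W_1\|_p\,\|\chi_ju\|_Y.
$$
Choose finitely many $c_k$, with $c_K=-\infty$, so that each of these $L^p$ norms
is at most $(2C_1)^{-1}$. This is the recursion \eqref{eq:recursion}, so
$\|u\|_Y\leq C\|f\|_2$.

{\em We next remove the weight}, using the support property once more. Let
$A_j=\{2^j\leq|z|<2^{j+1}\}$ and $\Sigma=\{x\geq|y|\}$. On $\Sigma\cap A_j$,
$j\geq1$, we have $x>2^{j-1}$. So there
$$
u-u^0=\sum_{k\geq j-1}E\big(\one_{x>2^{j-1}}\one_{A_k}Vu\big).
$$
Since $\|\one_{A_k}V\|_{L^\infty L^p}\leq C2^{-k(\delta+4/r)}$,
Lemma~\ref{lemma:2d} with $R=2^{k+2}$ yields
$$
\|\one_{\Sigma\cap A_j}(u-u^0)\|_{L^qL^r}
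\leq C\sum_{k\geq j-1}2^{-k(\delta-\sigma)}\|u\|_Y
\leq C2^{-j(\delta-\sigma)}\|f\|_2.
$$
Summing over $j$, and using the weighted estimate on $B_2$, we obtain
$\|\one_\Sigma u\|_{L^qL^r}\leq C\|f\|_2$. The maps $(x,y)\mapsto(y,x)$ and
$(x,y)\mapsto(-x,-y)$ preserve $P$ and the hypothesis on $V$, and the images of
$\Sigma$ under the group they generate cover the plane. Letting $I$ increase to
$\RR$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCF}
J.~A. Barcel\'o, B.~Cassano and L.~Fanelli,
{\em Unique continuation properties from one time for hyperbolic Schr\"odinger
equations}, arXiv:2306.05084.

\bibitem{Beceanu}
M.~Beceanu, {\em New estimates for a time-dependent Schr\"odinger equation},
Duke Math. J. 159 (2011).

\bibitem{BS}
M.~Beceanu and A.~Soffer,
{\em The Schr\"odinger equation with potential in rough motion}, arXiv:1103.0521.

\bibitem{BCP}
A.~Benedek, A.~P. Calder\'on and R.~Panzone,
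{\em Convolution operators on Banach space valued functions},
Proc. Nat. Acad. Sci. U.S.A. 48 (1962).

\bibitem{Bourgain}
J.~Bourgain, {\em Global wellposedness of defocusing critical nonlinear
Schr\"odinger equation in the radial case}, J. Amer. Math. Soc. 12 (1999).

\bibitem{DPV}
P.~D'Ancona, V.~Pierfelice and N.~Visciglia,
{\em Some remarks on the Schr\"odinger equation with a potential in
$L^r_tL^s_x$}, Math. Ann. 333 (2005).

\bibitem{DMPS}
B.~Dodson, J.~L. Marzuola, B.~Pausader and D.~Spirn,
{\em The profile decomposition for the hyperbolic Schr\"odinger equation},
arXiv:1708.08014.

\bibitem{EGS}
M.~B. Erdo\u{g}an, M.~Goldberg and W.~Schlag,
{\em Strichartz and smoothing estimates for Schr\"odinger operators with almost
critical magnetic potentials in three and higher dimensions},
Forum Math. 21 (2009).

\bibitem{GS:Nonelliptic}
J.-M. Ghidaglia and J.-C. Saut, {\em Nonelliptic Schr\"odinger equations},
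J. Nonlinear Sci. 3 (1993).

\bibitem{GS:Nonexistence}
J.-M. Ghidaglia and J.-C. Saut,
{\em Nonexistence of travelling wave solutions to nonelliptic nonlinear
Schr\"odinger equations}, J. Nonlinear Sci. 6 (1996).

\bibitem{GV}
J.~Ginibre and G.~Velo,
{\em Scattering theory in the energy space for a class of Hartree equations},
arXiv:math/9809183.

\bibitem{Goldberg}
M.~Goldberg, {\em Strichartz estimates for the Schr\"odinger equation with
time-periodic $L^{n/2}$ potentials}, J. Funct. Anal. 256 (2009).

\bibitem{IK}
A.~D. Ionescu and C.~E. Kenig,
{\em $L^p$ Carleman inequalities and uniqueness of solutions of nonlinear
Schr\"odinger equations}, Acta Math. 193 (2004).

\bibitem{Jensen}
T.~Jensen, {\em Unique continuation and Hardy's uncertainty principle for
hyperbolic Schr\"odinger equations}, arXiv:2510.09202.

\bibitem{JKL}
E.~Jeong, Y.~Kwon and S.~Lee,
{\em Uniform Sobolev inequalities for second order non-elliptic differential
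operators}, Adv. Math. 302 (2016).

\bibitem{KT}
M.~Keel and T.~Tao, {\em Endpoint Strichartz estimates},
Amer. J. Math. 120 (1998).

\bibitem{KM}
C.~E. Kenig and F.~Merle,
{\em Global well-posedness, scattering and blow-up for the energy-critical,
focusing, non-linear Schr\"odinger equation in the radial case},
Invent. Math. 166 (2006).

\bibitem{KPRV}
C.~E. Kenig, G.~Ponce, C.~Rolvung and L.~Vega,
{\em Variable coefficient Schr\"odinger flows for ultrahyperbolic operators},
Adv. Math. 196 (2005).

\bibitem{KPV}
C.~E. Kenig, G.~Ponce and L.~Vega,
{\em On unique continuation for nonlinear Schr\"odinger equations},
Comm. Pure Appl. Math. 56 (2003).

\bibitem{KRS}
C.~E. Kenig, A.~Ruiz and C.~D. Sogge,
{\em Uniform Sobolev inequalities and unique continuation for second order
constant coefficient differential operators}, Duke Math. J. 55 (1987).

\bibitem{MMRZ}
Z.~Ma, C.~Miao, M.~Rosenzweig and J.~Zheng,
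{\em Global well-posedness and scattering for mass-critical Hartree equation},
arXiv:2609.28454.

\bibitem{MMT}
J.~Marzuola, J.~Metcalfe and D.~Tataru,
{\em Strichartz estimates and local smoothing estimates for asymptotically flat
Schr\"odinger equations}, J. Funct. Anal. 255 (2008).

\bibitem{NRT}
A.~Nachman, I.~Regev and D.~Tataru,
{\em A nonlinear Plancherel theorem with applications to global well-posedness for
the defocusing Davey--Stewartson equation and to the inverse boundary value
problem of Calder\'on}, Invent. Math. 220 (2020).

\bibitem{RS}
I.~Rodnianski and W.~Schlag,
{\em Time decay for solutions of Schr\"odinger equations with rough and
time-dependent potentials}, Invent. Math. 155 (2004).

\bibitem{SW}
J.-C. Saut and Y.~Wang, {\em On the hyperbolic nonlinear Schr\"odinger equations},
Adv. Contin. Discrete Models (2024), Article 15.

\bibitem{Schlag}
W.~Schlag, {\em Dispersive estimates for Schr\"odinger operators: a survey},
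arXiv:math/0501037.

\bibitem{Soffer-Wu}
A.~Soffer and X.~Wu, {\em Local decay estimates}, preprint, 2022.

\bibitem{Taira}
K.~Taira, {\em Strichartz estimates for non-degenerate Schr\"odinger equations},
arXiv:1708.01989.

\bibitem{TVZ}
T.~Tao, M.~Visan and X.~Zhang,
{\em Minimal-mass blowup solutions of the mass-critical NLS},
Forum Math. 20 (2008).

\end{thebibliography}

\end{document}
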